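# Equivalence of deterministic pushdown automata is decidable in doubly exponential space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that language equivalence of deterministic pushdown automata is in 2-EXPSPACE, and that inequivalent automata are distinguished by a word of at most triply exponential length. The same bounds hold for equality of the unfoldings of recursive program schemes, that is, of cyclic term graphs whose shared definitions take parameters. The best previous upper bound, due to Stirling (2002), was non-elementary.

## 1. Introduction

Garner [5] treats a term graph as an intensional object whose extensional collapse is an ordinary term. His construction covers graphs that share definitions with parameters (his §4) and cyclic graphs (his §5). When both features are present and substitution is among the operations, a finite term graph over a first-order signature is a *recursive program scheme*, such as

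$$F(x)=f(x,F(G(x))),\qquad G(x)=g(x,x).$$

A basic question about any syntax with sharing, which Garner does not take up, is how to tell whether two presentations have the same collapse. For schemes, Courcelle [4] showed that this question is equivalent to the equivalence problem for deterministic pushdown automata (DPDA), posed by Ginsburg and Greibach in 1966 [6].

**Previous results.** Sénizergues [11] proved that DPDA equivalence is decidable. Stirling [13] gave a primitive recursive algorithm, whose running time is a tower of exponentials of height growing with the input; Jančar [9] made this bound explicit. To my knowledge it has not been improved, and the only known lower bound is P-hardness (see [10, Table 1]). Elementary bounds were known for subclasses, such as finite-turn automata [12] and one-counter automata [1].

The tower comes from the length of words that avoid Zimin patterns. Sénizergues [12] showed that an elementary bound on this length would give an elementary algorithm. Carayol and Göller [2], and independently Conlon, Fox and Sudakov [3], proved that no such bound exists. Nearby problems are provably hard: bisimilarity of nondeterministic first-order grammars is Ackermann-complete [9, 10], and equivalence of order-four recursion schemes is undecidable [14].

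We prove that DPDA equivalence is elementary.

**Theorem 1.** *Let $n$ be the size of the input.*

1. *Language equivalence of two DPDA, with arbitrary $\varepsilon$-moves, is decidable in space $2^{2^{\mathrm{poly}(n)}}$.*
2. *If the languages differ, they differ on a word of length at most $2^{2^{2^{\mathrm{poly}(n)}}}$.*
3. *The same bounds hold for equality of the trees generated by two first-order recursive program schemes, and for the depth of their first difference.*

We do not improve the lower bound.

**Method.** As in [11, 13, 8], we follow a shortest distinguishing word and repeatedly "balance" the two configurations, so that both become small expressions over a common stack. Stirling's extension theorem forbids deep Zimin patterns in the stack built this way. Balancing (Lemma 4) and the extension theorem (Lemma 3) are known, and we reprove the forms we need. Elimination of a variable by solving $x=H$ is also standard [8].

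The new ingredient is a balancing procedure that has only *polynomially many* relevant stack segments of each length (Proposition 13). Such a stack cannot avoid Zimin patterns for long.

The growth of the stack above a given level is determined, up to few choices, until one side reads below that level. Our procedure records such a read and later redirects it, much as graph unification does [7]. It also forgets these records, by a rule chosen so that only boundedly many reads affect a given segment. A segment of length $r$ is then described by boundedly many choices, each from a set of size polynomial in $r$.

Below, "exponential" means at most $2^{\mathrm{poly}(n)}$, and "doubly exponential" means at most $2^{2^{\mathrm{poly}(n)}}$.

## 2. Trees and first differences

Fix a finite nonempty ordered alphabet $A$ and a set of *outputs*. Order $A^*$ by length and then lexicographically. Add a greatest element $\infty$, with $u\infty=\infty$. Concatenation of finite words is strictly monotone in both arguments.

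A *tree* is a map $t$ from $A^*$ to outputs and variables such that, if $t(u)$ is a variable, then $t(uv)=t(u)$ for all $v$. Thus variables behave as leaves. A tree without variables is *closed*. The subtree $t\cdot u$ is given by $(t\cdot u)(v)=t(uv)$.

A substitution $\sigma$ replaces each leaf $x$ by a tree $\sigma_x$. We write $t\sigma$ for the result, and compose so that $t(\rho\sigma)=(t\rho)\sigma$. These operations act componentwise on pairs of trees.

Let $\delta(s,t)$ be the least word at which $s$ and $t$ differ, or $\infty$ if $s=t$. Put $\delta(\sigma,\tau)=\min_x\delta(\sigma_x,\tau_x)$. The following facts are immediate.

**(D1)** $\delta(r,t)\ge\min(\delta(r,s),\delta(s,t))$. Hence $\delta(s,s')>\delta(s,t)$ implies $\delta(s',t)=\delta(s,t)$.

**(D2)** $\delta(s,t)\le u\,\delta(s\cdot u,t\cdot u)$, with equality if $u$ is a prefix of $\delta(s,t)$.

**(D3)** $\delta(t\sigma,t\tau)=\min_x u_x\,\delta(\sigma_x,\tau_x)\ge\delta(\sigma,\tau)$. Here $x$ ranges over the variables of $t$, and $u_x$ is the least position of $x$ in $t$.

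A *conflict* of a pair $P$ is a prefix-minimal word at which its two trees differ. No variable occurs at a proper prefix of a conflict, and every difference in $P\sigma$ extends a conflict of $P$. Therefore:

**(D4)** $\delta(P\sigma)=\min_u u\,\delta((P\cdot u)\sigma)$, where $u$ ranges over the conflicts of $P$.

A conflict $u$ is *rigid* if both labels at $u$ are outputs. Otherwise $P\cdot u$ consists of a variable $x$ and a tree $H\ne x$. In that case let $H^*$ be the unique tree with $H^*=H[x\mapsto H^*]$. Its variables are those of $H$ other than $x$. We call $\mu=[x\mapsto H^*]$ the *solution* of the conflict.

**(D5)** $\delta(\sigma,\mu\sigma)=\delta(\sigma_x,H\sigma)$.

Indeed, $\sigma'=\mu\sigma$ differs from $\sigma$ at most at $x$, and $\sigma'_x=H\sigma'$. If $\sigma'=\sigma$, both sides are $\infty$. Otherwise $\delta(H\sigma,H\sigma')>\delta(\sigma_x,\sigma'_x)$ by (D3), and (D1) gives the claim.

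**Lemma 2.** *Let $P_0,\dots,P_m$ be pairs involving at most $k$ variables in total. Say that $\sigma$ "fits with word $w$" if $\delta(P_0\sigma)=w\neq\infty$ and $\delta(P_i\sigma)>w$ for all $i\ge1$. There is a set $\Theta$ of at most $k+1$ fitting substitutions such that the word of every fitting substitution has, as a prefix, the word of some $\theta\in\Theta$.*

*Proof.* We use induction on $k$. Let $v=\min_i\delta(P_i)$, and let $j$ be the largest index attaining it. If $v=\infty$, nothing fits. Otherwise $v$ is a conflict of $P_j$, and all conflicts of all the pairs are at least $v$.

Let $\sigma$ fit with word $w$, and put $y=\delta((P_j\cdot v)\sigma)$. By (D4),
$$vy\ge\delta(P_j\sigma)\ge w\ge v.$$
If $vy=w$, then $j=0$. So the identity fits with word $v$, which is a prefix of $w$. This case always occurs if the conflict is rigid, since then $y=\varepsilon$.

Suppose $vy>w$, and let $\mu$ be the solution of the conflict. It does not depend on $\sigma$. By (D5), $\delta(\sigma,\mu\sigma)=y$. If $u$ is a conflict of some $P_i$ and $uz\le w$, then $z<y$. By (D3), replacing $\sigma$ by $\mu\sigma$ does not change the labels of $(P_i\cdot u)\sigma$ at such a $z$. So $\mu\sigma$ also fits with word $w$, by (D4).

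Thus $\sigma$ fits the pairs $P_i\mu$, which involve fewer variables. Take a set $\Theta'$ for these pairs by induction. Let $\Theta$ consist of all $\mu\theta$ with $\theta\in\Theta'$, together with the identity if it fits. ∎

**Lemma 3** (extension theorem [13]; see also [9]). *Work over $k$ variables. Let $P$ be a pair and let $\rho_1,\dots,\rho_m,\sigma$ be substitutions, with $m>k$. For $S\subseteq[m]=\{1,\dots,m\}$, let $\sigma_S=\rho_S\sigma$, where $\rho_S$ is the product of the $\rho_i$ with $i\in S$, in increasing order. Then*
$$\delta(P\sigma_{[m]})\ge\min_{S\ne[m]}\delta(P\sigma_S).$$

*Proof.* We show by induction on $|\mathcal X|$ that the following situation is impossible. There are a set $\mathcal X$ of fewer than $m$ variables, a substitution $\theta$ whose values use only variables from $\mathcal X$, and a finite word $w$, such that

- $\delta(\sigma_S,\theta\sigma_S)>w$ for all $S$;
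- $\delta(P\sigma_S)>w$ for all $S\ne[m]$, while $\delta(P\sigma_{[m]})=w$.

The lemma is the case where $\theta$ is the identity.

By (D1) and (D3) we may replace $P$ by $P\theta$, so that its variables lie in $\mathcal X$. By (D4), $w=uw'$ for a conflict $u$ such that $\delta((P\cdot u)\sigma_S)$ equals $w'$ for $S=[m]$ and exceeds $w'$ for all other $S$. Since $m\ge1$, this conflict is not rigid. Its solution $\mu$ eliminates a variable $x\in\mathcal X$.

For $S\subseteq\{2,\dots,m\}$, (D5) gives $\delta(\sigma_S,\mu\sigma_S)>w'$. Hence $\delta(\sigma_S,\theta\mu\sigma_S)>w'$ by (D1) and (D3). So the same situation occurs with the set $\mathcal X\setminus\{x\}$, the substitution $\theta\mu$, the pair $(P\cdot u)\rho_1$, the list $\rho_2,\dots,\rho_m$ and the word $w'$. ∎

## 3. Pushdown systems

A *system* has states $Q$, stack symbols $\Gamma$, letters $A$ and finitely many outputs. Each *mode* $qZ\in Q\times\Gamma$ is of one of two kinds.

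- A *popping* mode has a silent rule $qZ\to p$.
- A *reading* mode has an output and, for each $c\in A$, one rule $qZ\xrightarrow{c}p\gamma$ with $\gamma\in\Gamma^*$.

A configuration $q\alpha$ denotes a tree $[\![q\alpha]\!]$ over variables $x_p$ $(p\in Q)$. We set $[\![q]\!]=x_q$. For a popping mode, $[\![qZ\alpha]\!]=[\![p\alpha]\!]$. For a reading mode, the root carries its output and $[\![qZ\alpha]\!]\cdot c=[\![p\gamma\alpha]\!]$. Write $[\![\alpha]\!]$ for the substitution $x_q\mapsto[\![q\alpha]\!]$. Then $[\![\alpha\beta]\!]=[\![\alpha]\!][\![\beta]\!]$.

We study the following problem: **given reading modes $X_1,X_2$ whose trees are closed, decide whether $[\![X_1]\!]=[\![X_2]\!]$.** Both problems in Theorem 1 reduce to it by standard constructions, which we recall. Temporarily allow arbitrary silent rules $qZ\to p\gamma$.

*Automata.* Add a bottom symbol that is never popped, and a rejecting sink for missing moves. Keep a bit in the state recording whether a final state has been visited since the last letter was read. Reading modes output this bit. The tree of the initial mode is then the characteristic function of the language, once infinite silent runs are treated as below.

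*Schemes.* The stack symbols are the vertices of the term graphs forming the bodies of the definitions. The states are $0$, the argument positions, and a sink with its own output. Write $v_i$ for the $i$-th child of $v$.

- If $v$ is a constructor, then $0v$ outputs it and $0v\xrightarrow{i}0v_i$. Missing children lead to the sink.
- If $v$ calls a definition whose body has root $v'$, then $0v\to0v'v$ and $iv\to0v_i$.
- If $v$ is the $i$-th parameter, then $0v\to i$.

Unused modes lead to the sink. In both reductions we take the disjoint union of the two resulting systems.

*Removing other silent rules.* Follow the silent run from a mode $qZ$.

- If it empties the stack, make $qZ$ a popping mode.
- If it reaches a reading configuration $p\gamma$, give $qZ$ the output and the successors of $p\gamma$.
- If it is infinite, make $qZ$ a reading mode leading to the sink. For an automaton, its output says whether the bit is ever set in this run. For a scheme, its output is the symbol for an undefined subtree.

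In the second case $|\gamma|$ is polynomial. To see this, consider the moments after which the stack never gets lower. They have distinct modes, as the run is finite, and between consecutive such moments the stack grows by at most the length of one rule. The three cases are distinguished in polynomial time by pushdown reachability.

From now on $n\ge2$ bounds $|Q|$, $|\Gamma|$, $|A|$, the number of outputs, and $|\gamma|$ in every rule.

### Exit words and balancing

If $X$ is a reading mode and $x_p$ occurs in $[\![X]\!]$, its least position $e(X,p)$ is an *exit word* of $X$. Exit words are nonempty. The words that empty the stack are generated by a context-free grammar with at most $n^3$ nonterminals and right-hand sides of length at most $n+1$. So exit words have length at most
$$M=(n+1)^{n^3}.$$

We say that $X$ *stalls* on $w$ if no exit word of $X$ is a prefix of $w$. For a tree $s$, let $X[s]$ be obtained from $[\![X]\!]$ by replacing each $x_p$ by $s\cdot e(X,p)$.

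**Lemma 4** (balancing). *If $\delta([\![X]\!]\tau,s)=w\ne\infty$ and $X$ stalls on $w$, then $\delta(X[s],s)=w$. If $[\![X]\!]\tau=s$, then $X[s]=s$.*

*Proof.* For $e=e(X,p)$ we have $([\![X]\!]\tau)\cdot e=\tau_{x_p}$. This gives the second claim. For the first, $e\,\delta(\tau_{x_p},s\cdot e)\ge w$ by (D2), and equality is excluded because $X$ stalls. By (D3), $\delta([\![X]\!]\tau,X[s])>w$. Now apply (D1). ∎

Let $U$ be the set of suffixes of words $c\,e_1\cdots e_k$, where $c\in A$, $0\le k\le n$, and the $e_i$ are exit words. Its words have length at most $L=1+nM$. Put
$$\kappa=n|U|^2,\qquad B=1+n(L+M).$$
The numbers $M,L,|U|,\kappa,B$ are all exponential.

## 4. Balancing with a memory

### 4.1 The procedure

The procedure reads an input word from left to right, looking at most $L$ letters ahead. It creates *nodes* $d_0,d_1,\dots$, each but the first being a child of an earlier node. We picture them as growing upwards. Write $a\le b$ if $a$ is $b$ or an ancestor of $b$. The *height* $\mathrm{ht}(b)$ is the distance from $b$ to the root $d_0$.

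Each node $d$ has a *label* $(\alpha,X,q,\beta)$, where $\alpha,\beta\in\Gamma^*$, $X$ is a reading mode and $q\in Q$. We call $\alpha=\alpha(d)$ its *block*. The root has label $(\varepsilon,X_1,q,Z)$, where $X_2=qZ$.

Let $\sigma_\#$ send every variable to the constant tree labelled by a fresh output $\#$. Define
$$\mathrm{st}(d_0)=\varepsilon,\qquad \mathrm{st}(d)=\alpha(d)\,\mathrm{st}(\text{parent of }d),\qquad \sigma(d)=[\![\mathrm{st}(d)]\!]\sigma_\#.$$
The *pair* of $d$ is
$$P(d)=(X[s],s),\qquad\text{where } s=[\![q\beta]\!]\sigma(d).$$
In particular, $P(d_0)=([\![X_1]\!],[\![X_2]\!])$.

When $d_i$ has been created, the procedure has an unread input $w_i$, a set $\mathrm{Op}_i$ of *open* nodes, and a set $\mathrm{Mem}_i$ of *entries*. Initially $\mathrm{Op}_0=\{d_0\}$ and $\mathrm{Mem}_0=\emptyset$. If $w_i=\varepsilon$, the procedure stops. Otherwise *phase $i$* creates $d_{i+1}$.

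**Heads.** A phase uses one or two *heads*. A head is a tuple $(q,u,\gamma,\alpha,b)$, with a state $q$, a *buffer* $u\in U$, words $\gamma,\alpha\in\Gamma^*$, and a node $b$ called its *location*. Its *value* is
$$\big([\![q\gamma\alpha]\!]\sigma(b)\big)\cdot u.$$
An entry consists of a node, a *key* in $Q\times U\times U$, a stored head, and an integer *tag*.

To *normalise* a head, apply the following steps for as long as possible.

1. If $\gamma=Z\gamma'$ and $qZ\to p$, replace $(q,\gamma)$ by $(p,\gamma')$.
2. If $\gamma=Z\gamma'$, $u=cu'$ and $qZ\xrightarrow{c}p\eta$, replace $(q,u,\gamma)$ by $(p,u',\eta\gamma')$.
3. If $\gamma=\varepsilon$ and $\alpha=Z\alpha'$, replace $(\gamma,\alpha)$ by $(Z,\alpha')$.
4. If $\gamma=\alpha=\varepsilon$, form the key $(q,u,y)$, where $y$ is the longest prefix of the unread input that lies in $U$.
   - If $b$ is available to this head and $\mathrm{Mem}_i$ has an entry at $b$ with this key, the head **jumps**: it becomes a copy of the stored head.
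   - Otherwise it **passes** $b$: it becomes $(q,u,\varepsilon,\alpha(b),\text{parent of }b)$. If $b$ is the root, the run aborts.

Here a node is *available* to a head if it lies in $\mathrm{Op}_i$ and that head has not yet passed it in this phase. A jump does not change availability. All steps except jumps preserve the value.

A head to which no step applies is *stable*. It has $u=\varepsilon$ and $\gamma=Z\gamma'$, and its *top mode* $qZ$ is reading.

**Phase $i$.** Let $d_i$ have label $(\alpha,X,q,\beta)$.

*Opening.* Read a letter $c$, and let $X\xrightarrow{c}p_0Z_1\cdots Z_k$. For $t=1,\dots,k$, consider the mode $X'=p_{t-1}Z_t$.

- If $X'$ is popping, let $p_t$ be its target.
- If an exit word $e(X',p)$ is a prefix of the unread input, read it and put $p_t=p$.
- Otherwise $X'$ stalls. Let $v\in U$ be the word read so far in this phase. Normalise the head $(q,v,\varepsilon,\beta,d_i)$, and finish with $X'$ and this head.

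If no mode stalls, let $v\in U$ be the word read in the opening. Start the race with the two heads
$$(q,e(X,p_k),\varepsilon,\beta,d_i)\qquad\text{and}\qquad(q,v,\varepsilon,\beta,d_i).$$

*Race.* Normalise the first head and then the second. If the top mode of a head stalls on the unread input, finish with that mode and the **other** head; test the first head first. Otherwise read one letter, put it in both buffers, and repeat.

*Finish.* To finish with a mode $X'$ and a stable head $(q',\varepsilon,\gamma,\alpha',b)$, create $d_{i+1}$ as a child of $b$, with label $(\alpha',X',q',\gamma)$. Let $\mathrm{Op}_{i+1}$ consist of $d_{i+1}$ and the nodes still available to this head.

**Memory.** Phase $i$ *crosses* $a\in\mathrm{Op}_i$ if some head passes $a$ during it. The indices $i$ with $a\in\mathrm{Op}_i$ form an interval. Cut this interval after each $i$ whose phase crosses $a$. The pieces are the *$a$-epochs*. We also say that $d_j$ belongs to the epoch containing $j$.

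During a race, at the first moment in the phase when a head passes a node $a\in\mathrm{Op}_i$, *prepare* an entry at $a$ as follows.

- Its key is the key just formed.
- Its stored head is a copy of the other head at that moment.
- Its tag is the least height of a node in the $a$-epoch ending at $i$.

We call this *the entry of that epoch*. If a phase crosses $a$ and leaves it open, the phase had two heads, so this entry exists.

Finally, $\mathrm{Mem}_{i+1}$ consists of those entries, in $\mathrm{Mem}_i$ or prepared in phase $i$, whose node lies in $\mathrm{Op}_{i+1}$ and whose tag is less than $\mathrm{ht}(d_{i+1})$.

### 4.2 Basic properties

**(S1)** A head is located at or above every node available to it. A head stored at $a$ is located at or above $a$.

These two statements follow together by induction, since at the first passing of $a$, the node $a$ is still available to the other head. Consequently the open nodes lie on the path from the root to $d_i$, and a head passes its available nodes from top to bottom. This gives the next property.

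**(S2)** The set $\mathrm{Op}_{i+1}\setminus\{d_{i+1}\}$ is a lower segment of $\mathrm{Op}_i$. By the time a phase first passes an open node $a$, it has passed every open node above $a$.

**(S3)** An entry prepared at $a$ in phase $i$ lies in $\mathrm{Mem}_j$, for $j>i$, exactly when $a\in\mathrm{Op}_j$ and the heights of $d_{i+1},\dots,d_j$ all exceed its tag.

**(S4)** $\mathrm{Mem}_j$ has at most $\kappa$ entries at each node.

Property (S3) restates the definition. For (S4), an entry is prepared only for a key that has no entry at that node in the current memory, so the keys at a node are distinct.

**Lemma 5.** *In every head, $|\gamma|,|\alpha|\le B$. Hence all labels lie in a set $\Lambda$ of doubly exponential size.*

*Proof.* Define the weight of a head to be $\max(1,|\gamma|)+n|u|$. No normalisation step other than a jump increases it. Call a head *light* if its weight is at most $1+nL$. Heads created in an opening are light.

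Suppose a light stable head with $\gamma=Z\gamma'$ is given a letter in the race. Its top mode did not stall, so it is starting to receive one of its exit words. Unless the phase ends first, it receives the rest of this word, using only steps 1 and 2, and arrives at a light head with empty buffer and with $\gamma'$ in place of $\gamma$. Call the intermediate heads *leaving*. A leaving head has weight at most $1+nL+nM=B$, and the part of its exit word not yet received is a prefix of the unread input.

We claim that every head is light or leaving. Only jumps need checking. If a head was leaving when it was stored, the rest of its exit word lies in $U$. It is therefore a prefix of the component $y$ of the key. So it is again a prefix of the unread input whenever the entry is used, and the restored head is leaving.

Thus $|\gamma|\le B$. Every $\alpha$ is a suffix of an earlier block or of the last component of an earlier label, so $|\alpha|\le B$ too. ∎

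The *pair of an entry* at $b$ with key $(q,u,y)$ consists of $\sigma(b)_{x_q}\cdot u$ and the value of its stored head.

We will need the main invariant for other substitutions than the actual ones. To *evaluate over $(a,\tau)$* means to compute all values and pairs at nodes $\ge a$ with the substitution $\tau$ in place of $\sigma(a)$. This does not change the run.

**Lemma 6.** *Let $a\in\mathrm{Op}_j$, let $w_j=cw'$ with $c\in A$, and let $v$ be a prefix of $w'$. Evaluate over $(a,\tau)$. Suppose that $\delta(P(d_j)\cdot c)=v$, and that the pair of each entry of $\mathrm{Mem}_j$ at a node $\ge a$ has $\delta>v$.*

*Then, until $a$ is passed or a letter beyond $cv$ is read, the pair of head values in each race and the pair of each new node have $\delta$ equal to the unread part of $v$.*

*Proof.* Consider an opening from a node with pair $(X[s],s)$, and write $X[s]=[\![X]\!]\lambda$. When $Z_t$ has been processed and a word $z$ has been read, the subtrees at $z$ are
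$$[\![p_tZ_{t+1}\cdots Z_k]\!]\lambda\qquad\text{and}\qquad s\cdot z.$$
For $t=k$ these are the values of the two new heads. Reading letters preserves the assertion by (D2). Finishing preserves it by Lemma 4, because a mode that stalls on the unread input also stalls on every prefix of it.

A new entry has $\delta$ equal to the unread part of $v$ when it is prepared. It is used only in later phases, after at least one more letter has been read. So every entry that is used, old or new, has $\delta$ greater than the unread part of $v$ at that time. Jumps therefore preserve the assertion by (D1). ∎

The same induction, with the second half of Lemma 4, gives **soundness**: if $[\![X_1]\!]=[\![X_2]\!]$, then on every input, the pairs of all nodes, races and entries consist of two equal trees.

Until Section 7, assume $[\![X_1]\!]\ne[\![X_2]\!]$. Consider the *main run*, whose input is $\delta([\![X_1]\!],[\![X_2]\!])$.

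**Lemma 7.** *The main run never passes the root, and it stops after finitely many steps. For each $i$ we have $\delta(P(d_i))=w_i$, and these words strictly decrease in length. The pair of each entry has $\delta$ equal to the unread input at the time it was prepared.*

*Proof.* The statements about $\delta$ follow from Lemma 6 at the root, with the actual substitution. Each phase reads a letter. By induction, no head value contains the output $\#$. A head about to pass the root would have the constant value $\#$, so this never happens.

It remains to show that normalisation terminates. Between jumps it clearly does. A jump occurs at the highest available node, and the set of available nodes only shrinks. So an infinite normalisation would eventually use entries at a single node only.

This would give a cycle of distinct entries at that node, in which the second tree of each pair equals the first tree of the next. These entries were prepared in different phases, so their values of $\delta$ are finite and distinct. The least of them contradicts (D1). ∎

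## 5. Few segments occur on a highest branch

### 5.1 Which old nodes can be revisited

For $a\in\mathrm{Op}_i$, let $H_i(a)$ be the set of nodes $b\ge a$ satisfying one of the following:

- $b\le d_i$;
- $b$ is at or below the location of a head stored in an entry of $\mathrm{Mem}_i$ at a node $\ge a$.

**Lemma 8.** *If $d_l\in H_j(a)$ and $l\le i\le j$, then $d_l\in H_i(a)$.*

*Proof.* It suffices to show that $H_{i+1}(a)\subseteq H_i(a)\cup\{d_{i+1}\}$ when $a$ is open at both indices. During phase $i$, a head stays within $H_i(a)$ for as long as $a$ is available to it. This applies to the finishing head. It also applies to each head stored during this phase at a node $\ge a$. ∎

**Lemma 9.** *The nodes of $H_j(a)$ belong to at most $\kappa+1$ different $a$-epochs.*

*Proof.* By (S4), it suffices to prove the following claim by induction on $j$: if $b\in H_j(a)$ belongs to an $a$-epoch $E$ not containing $j$, then the entry of $E$ lies in $\mathrm{Mem}_j$. Let $t\le\mathrm{ht}(b)$ be the tag of that entry.

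Suppose first that $b\le d_j$. Then $\mathrm{ht}(d_j)>t$, and $b\in H_{j-1}(a)$ by Lemma 8. The entry was either prepared in phase $j-1$ or, by induction, lies in $\mathrm{Mem}_{j-1}$. In both cases it lies in $\mathrm{Mem}_j$.

Otherwise $b$ is at or below the head stored in an entry of $\mathrm{Mem}_j$ at some $a'\ge a$. Let this be the entry of the $a'$-epoch $E'$, ending at $i<j$, and let $t'$ be its tag. The heights of $d_{i+1},\dots,d_j$ exceed $t'$. By (S2), $E'$ is contained in one $a$-epoch.

If $E'\subseteq E$, then $t\le t'$, and (S3) gives the claim.

If not, then $E$ precedes $E'$, since $b$ already existed in phase $i$. By Lemma 8, $b\in H_i(a)$, so by induction the entry of $E$ lies in $\mathrm{Mem}_i$. Hence all nodes of $E'$ have height greater than $t$. Thus $t<t'$, and again (S3) gives the claim. ∎

For $i>0$, the *guard* of $d_i$ is the highest node of $\mathrm{Op}_i\setminus\{d_i\}$.

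**Lemma 10.** *On any branch, at most $\kappa+1$ nodes have the same guard.*

*Proof.* All nodes with guard $a$ on a branch lie in $H_j(a)$, where $d_j$ is the highest of them. By Lemma 9, it suffices to show that they belong to different $a$-epochs.

Suppose that $d_l<d_j$ both have guard $a$ and belong to the same $a$-epoch. Then $d_l\notin\mathrm{Op}_j$. Let $i\in[l,j)$ be the last index at which $d_l$ is open. Call a node *old* if it was created before $d_l$.

None of the phases $l,\dots,i$ crosses $a$. So every entry at $a$ in $\mathrm{Mem}_i$ or $\mathrm{Mem}_{i+1}$ stores a head located at an old node.

In phase $i$ the finishing head passes $d_l$. It is then at an old node, and its highest available node is $a$. From then on it only moves to parents or jumps through entries at $a$, so it stays at old nodes.

Thus the parent of $d_{i+1}$ is old, and the only nodes $\ge a$ in $\mathrm{Op}_{i+1}$ are $a$ and $d_{i+1}$. There are no entries at $d_{i+1}$ yet. Hence $H_{i+1}(a)$ contains only $d_{i+1}$ and old nodes. But $d_l\in H_j(a)$, contradicting Lemma 8. ∎

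### 5.2 Views and their continuations

For $a\le b$, let $W(a,b)\in\Lambda^*$ list, from bottom to top, the labels of the nodes $d$ with $a<d\le b$. Heights and tags *relative to $a$* are obtained by subtracting $\mathrm{ht}(a)$.

For $a\in\mathrm{Op}_j$, the *view* at $(a,j)$ consists of the following data:

- the label of $a$ and the word $W(a,d_j)$;
- the relative heights of the open nodes $a'\ge a$;
- for each such $a'$, the least relative height reached so far in its current epoch;
- for each such $a'$, its entries in $\mathrm{Mem}_j$, with relative tags and with each location $b$ replaced by $W(a,b)$.

The view and the unread input suffice to simulate the procedure until $a$ is first passed. In particular, by (S1), a head is located at an available node exactly when its height equals that of its highest available node.

Let $i$ be the last index of the $a$-epoch containing $j$. The *continuation* of $(a,j)$ consists of the views at $(a,j),\dots,(a,i)$, together with any entries prepared in phase $i$ at nodes $\ge a$, written as in a view. By (S2), all these data are fixed by the time $a$ is first passed.

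**Lemma 11.** *There is a doubly exponential number $\nu$ such that, in the main run, the pairs $(a,j)$ with any given view have at most $\nu$ different continuations.*

*Proof.* The case $w_j=\varepsilon$ contributes one continuation. Otherwise write $w_j=cw'$.

Let $V$ be the set of products of two factors of words in $U$. It has exponential size, contains $U$, and is closed under taking factors. Write $\sigma(a)=\pi\sigma'$, where each $\pi_{x_q}$ agrees with $\sigma(a)_{x_q}$ on $V$ and has a fresh variable at every position in $VA\setminus V$. There are at most $(n+1)^{n|V|}$ possibilities for $\pi$, and at most $k=n^2|V|$ fresh variables.

Since $V$ is closed under factors, for every tree $G$ over the variables $x_q$,

$$G\pi\text{ has no variable at any position in }V. \tag{$*$}$$

In particular, $(G\pi\theta)\cdot u=((G\pi)\cdot u)\theta$ for all $u\in U$ and all $\theta$.

Fix the view, $c$ and $\pi$, and evaluate over $(a,\pi\theta)$. By $(*)$, the pair $P(d_j)\cdot c$ has the form $P_0\theta$, and the pairs of the entries in the view have the form $P_1\theta,\dots,P_m\theta$. The pairs $P_0,\dots,P_m$ depend only on the fixed data.

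By Lemma 7, $\sigma'$ fits these pairs with word $w'$. Lemma 2 gives a fitting $\theta$, from a fixed set of size at most $k+1$, whose word $v$ is a prefix of $w'$. So Lemma 6 applies over $(a,\pi\theta)$.

We claim that the procedure reads no letter beyond $cv$ before it passes $a$. Suppose it does. Consider the first opening, or the first single-letter step of a race, in which this happens. Let $z$ be the part of $cv$ that is unread just before that opening or step. Then $z$ is a prefix of a word in $U$, and it is strictly shorter than the actual unread input.

Evaluated over $(a,\pi\theta)$, the two current trees differ at $z$. For the opening of phase $j$ this holds by the choice of $\theta$, and at later moments it holds by Lemma 6. However, their labels at $z$ do not depend on $\theta$:

- In a race, $z=\varepsilon$ and both heads are stable.
- Before an opening, the pair is $(X[s],s)$, with $s$ of the form $G\pi\theta$. Each label at $z$ is an output of $[\![X]\!]$, or $s(z)$, or $s(ez')$ for an exit word $e$ and a suffix $z'$ of $z$. Both $z$ and $ez'$ lie in $V$, so $(*)$ applies.

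Replacing $\theta$ by $\sigma'$, we find that the actual trees also differ at $z$. This is impossible, because their first difference is the whole unread input. The claim follows.

The continuation is therefore determined by the view, $c$, $v$, and the next $L$ letters after $cv$ (or all remaining letters, if there are fewer). We may take
$$\nu=1+n\,(n+1)^{n|V|}\,(k+1)\,(n+1)^L.\qquad∎$$

### 5.3 Counting

We use the following observation twice.

**(S5)** If $b\in H_i(a)$ has relative height at most $r$, then $W(a,b)$ is a prefix of one of at most $1+\kappa r$ words determined by the view at $(a,i)$.

These words are $W(a,d_i)$ and the words of the heads stored at nodes of relative height less than $r$. Indeed, if $b$ is at or below a head stored at $a'$, and $\mathrm{ht}(a')\ge\mathrm{ht}(b)$, then $b\le a'\le d_i$.

Call $(a,j)$ an *anchor* if $a\in\mathrm{Op}_j$ and no earlier node of the $a$-epoch of $d_j$ is lower than $d_j$. Its *rise* is $\mathrm{ht}(d_j)-\mathrm{ht}(a)$. Put
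$$C=2\nu|\Lambda|(\kappa+2),$$
which is doubly exponential.

**Lemma 12.** *For $r\ge1$, the anchors of rise at most $r$ have at most $|\Lambda|(Cr^3)^\kappa$ different views.*

*Proof.* If $d_j=a$, the view is determined by a label. For every other anchor $(a,j)$, we reconstruct its view from that of an earlier anchor having fewer entries at $a$.

The first $a$-epoch has no anchor other than $a$ itself. Its entry has tag $\mathrm{ht}(a)$, so it lies in $\mathrm{Mem}_j$. Take the most recent entry at $a$ in $\mathrm{Mem}_j$, and let its epoch $E$ end at $i<j$. Let $d_{j'}$ be the last node of least height in $E$.

Then $(a,j')$ is an anchor. By (S3), all of $d_{j'+1},\dots,d_j$ are higher than $d_{j'}$. So this anchor has rise at most $r$, and all entries at $a$ in $\mathrm{Mem}_{j'}$ survive in $\mathrm{Mem}_j$. The latter also contains the entry of $E$, so it has strictly more entries at $a$.

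Put $h=\mathrm{ht}(d_j)$. We claim that

$$\mathrm{ht}(d_l)\ge h\qquad\text{for } i<l\le j. \tag{$**$}$$

Let $d_l$ be the last node of least height in this range. If its $a$-epoch ended before $j$, the entry of that epoch would have tag $\mathrm{ht}(d_l)$ and would lie in $\mathrm{Mem}_j$. This contradicts the choice of $E$. So $d_l$ belongs to the epoch of $d_j$, and $(**)$ follows because $(a,j)$ is an anchor.

Now fix the view at $(a,j')$. Choose its continuation, in at most $\nu$ ways. This gives the view at $(a,i)$ and the entries prepared in phase $i$. By $(**)$, all proper ancestors of $d_j$ have index at most $i$. We make three further choices.

- The parent $b$ of $d_j$ lies in $H_i(a)$, by Lemma 8. By (S5), there are at most $r(1+\kappa r)$ choices for $W(a,b)$.
- There are at most $|\Lambda|$ choices for the label of $d_j$.
- The set $\mathrm{Op}_j\setminus\{d_j\}$ is a lower segment of $\mathrm{Op}_i$. There are at most $r$ choices for the relative height of its top.

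These choices determine the view at $(a,j)$. To see this, let $a'\ge a$ lie in $\mathrm{Op}_j\setminus\{d_j\}$. Phase $i$ crossed $a'$, by (S2). By $(**)$, the least height so far in the current $a'$-epoch is $h$. For the same reason, every entry prepared at $a'$ in phases $i+1,\dots,j-1$ has tag at least $h$, and so is absent from $\mathrm{Mem}_j$. The entries at $a'$ in $\mathrm{Mem}_j$ are therefore exactly those, in $\mathrm{Mem}_i$ or prepared in phase $i$, with tag less than $h$. The node $d_j$ itself has no entries, and its epoch has just begun.

Let $\psi_s$ count the views of anchors of rise at most $r$ having at most $s$ entries at $a$. We have shown that
$$\psi_0\le|\Lambda|,\qquad \psi_{s+1}\le|\Lambda|+\psi_s\,\nu|\Lambda|\,r^2(1+\kappa r).$$
Hence $\psi_s\le|\Lambda|(Cr^3)^s$, and (S4) completes the proof. ∎

Let $d_*$ be the first node of maximum height in the main run. The *main branch* is the path from the root to $d_*$. A *window of length $r$* is a pair of nodes $a<d_l$ on the main branch such that $a\in\mathrm{Op}_l$ and $\mathrm{ht}(d_l)-\mathrm{ht}(a)=r$. Its *word* is $W(a,d_l)$.

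**Proposition 13.** *The windows of length $r\geq 1$ have at most $g(r)=C^{\kappa+1}r^{3\kappa+1}$ different words.*

*Proof.* Let $(a,d_l)$ be such a window, and let the $a$-epoch containing $l$ end at $i$. Among the nodes of this epoch up to $d_l$, let $d_j$ be one of least height. Then $(a,j)$ is an anchor of rise at most $r$. By Lemmas 11 and 12, its view and continuation can be chosen in at most $\nu|\Lambda|(Cr^3)^\kappa$ ways. Fix them.

Suppose that $d_*$ has index at most $i$. Then it is the first highest node among $d_j,\dots,d_i$. The continuation determines $W(a,d_*)$, and hence its prefix of length $r$.

Otherwise $d_l\in H_i(d_0)$ by Lemma 8, since $d_l\le d_*$. By (S2), none of the phases $l,\dots,i-1$ crosses an open node below $a$. So the entries of $\mathrm{Mem}_i$ at such nodes were prepared before $d_l$ existed. It follows that $d_l\in H_i(a)$, and (S5) leaves at most $1+\kappa r$ possibilities for its word.

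The total is at most $\nu|\Lambda|(Cr^3)^\kappa(2+\kappa r)\le g(r)$. ∎

## 6. Bounding the height

We use Zimin patterns with a side condition that controls silent pops.

For $\alpha\in\Gamma^*$, let $\mathrm{pop}_\alpha$ be the partial map on $Q$ that sends $q$ to $p$ when $q\alpha$ reaches $p$ by popping rules alone. Choose a linear order $<_\beta$ on $Q$ for every stack word $\beta$, as follows. The order $<_\varepsilon$ is arbitrary. The order $<_{Z\beta}$ is any order that makes $\mathrm{pop}_Z$ weakly monotone, on its domain, from $<_{Z\beta}$ to $<_\beta$. By composition, $\mathrm{pop}_\alpha$ is weakly monotone from $<_{\alpha\beta}$ to $<_\beta$.

For $W\in\Lambda^*$, let $\mathrm{st}(W)$ be the concatenation of its blocks from last to first. Thus $\mathrm{st}(b)=\mathrm{st}(W(a,b))\,\mathrm{st}(a)$. An occurrence $W(a,b)$ on a branch is said to be *based at* $a$.

A *$0$-pattern* is any nonempty word over $\Lambda$. An *$(i+1)$-pattern* is a word $WW'W$ such that $W$ is an $i$-pattern and $\mathrm{pop}_{\mathrm{st}(WW')}$ is weakly monotone for some linear order on $Q$. The word $W'$ may be empty.

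Define
$$f(0)=1,\qquad f(i+1)=(\kappa+2)\,f(i)^2\,\big(n!\,g(f(i))+1\big).$$

**Lemma 14.** *The word of every window of length $f(i)$ has an $i$-pattern as a factor.*

*Proof.* The case $i=0$ is clear. Put $r=f(i)$, and take a window of length $f(i+1)$ starting at $a$.

Write $\mathrm{Op}(d)$ for the open set at the creation of $d$. By (S2), $\mathrm{Op}(d)$ consists of $d$ and $\mathrm{Op}(\text{guard of }d)$. Every node $d$ along the window has $a\in\mathrm{Op}(d)$. So joining each of these nodes, other than $a$, to its guard gives an auxiliary rooted tree on $f(i+1)+1$ nodes.

By Lemma 10, each node has at most $\kappa+1$ children in this tree. The subtree of $b$ consists of those $d$ with $b\in\mathrm{Op}(d)$. These are consecutive nodes of the main branch, starting at $b$.

Call $b$ *big* if its subtree has more than $r$ nodes. A big node starts a window of length $r$ inside the given one. The root $a$ is big. If there are $m$ big nodes, then
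$$f(i+1)+1\le m+m(\kappa+1)r\le m(\kappa+2)r.$$
So $m>r(n!\,g(r)+1)$. We can therefore choose $n!\,g(r)+1$ big nodes whose heights differ pairwise by at least $r$.

By induction, fix an occurrence of an $i$-pattern in each word of a window of length $r$. To each chosen node associate two things: the word of its window, and the order $<_{\mathrm{st}(b)}$, where $b$ is the base of the fixed occurrence in that window. By Proposition 13, two chosen nodes agree on both.

This gives disjoint occurrences of one $i$-pattern $W$, based at nodes $b<b'$ with the same order. Write $W(b,b')=WW'$. The map $\mathrm{pop}_{\mathrm{st}(WW')}$ is weakly monotone for that common order, so $WW'W$ is an $(i+1)$-pattern. ∎

Let $\ell=\lfloor\log_2M\rfloor+1$ and $N=(n+1)(\ell+n+2)$. Both are polynomial in $n$.

**Lemma 15.** *No $N$-pattern occurs on the main branch.*

*Proof.* Suppose $W_N$ occurs, where $W_{i+1}=W_iW_i'W_i$ as in the definition. Put
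$$\omega_i=\mathrm{st}(W_i),\qquad \rho_{i+1}=\mathrm{st}(W_iW_i').$$
Then $\omega_{i+1}=\omega_i\rho_{i+1}$, and $\rho_{i+1}$ ends with $\omega_i$.

Let $I_i$ be the image of $\mathrm{pop}_{\omega_i}$. Then $I_{i+1}=\mathrm{pop}_{\rho_{i+1}}(I_i)\subseteq I_i$. This chain takes at most $n+1$ values. By the choice of $N$, there is a $j$ with
$$I_j=\dots=I_{j+\ell+n+1}=:I.$$
For $j<i\le j+\ell+n+1$, the map $\mathrm{pop}_{\rho_i}$ permutes $I$. It is weakly monotone for a linear order, so it fixes $I$ pointwise.

*Claim.* For $0\le t\le\ell$, a run that starts with stack $\omega_{j+t}$ and empties it in a state outside $I$ reads at least $2^t$ letters.

For $t=0$ this is the definition of $I$. For the inductive step, consider the top and bottom copies of $\omega_{j+t}$ in $\omega_{j+t+1}$. If the run left the top copy in a state of $I$, it would pop $\rho_{j+t+1}$ silently and end in $I$. So it leaves both copies in states outside $I$, and it reads at least $2^t$ letters in each. This proves the claim.

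Put $m=j+\ell$. Take an occurrence of $W_{m+n+1}$, based at $b$, and let $\sigma=\sigma(b)$. For each $S\subseteq\{m+1,\dots,m+n+1\}$, let $\rho_S$ be the product of the corresponding $\rho_i$ in increasing order. The occurrence contains a copy of $W_m$ whose base has stack $\rho_S\,\mathrm{st}(b)$. These copies are disjoint, and the one for the full set is the highest.

Let $d_S$ be the top node of the copy for $S$. All the $d_S$ have the same label $(\alpha,X,q,\beta)$. Hence
$$P(d_S)=(X[s_S],s_S),\qquad s_S=G\,[\![\rho_S]\!]\sigma,\qquad G=[\![q\beta\omega_m]\!].$$

Let $e$ be an exit word of $X$. There are two cases, and which one applies does not depend on $S$.

- If $G(e)$ is an output, then $s_S\cdot e=(G\cdot e)[\![\rho_S]\!]\sigma$.
- Otherwise $e=e'e''$, where $q\beta\omega_m$ empties its stack in some state $p$ on reading $e'$. Since $|e'|\le M<2^\ell$, the claim gives $p\in I$. Hence $[\![p\rho_S]\!]=x_p$. So $s_S\cdot e=\sigma_{x_p}\cdot e''$, a closed tree that does not depend on $S$.

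There is therefore a single pair $P$, over the at most $n$ variables $x_p$, such that $P(d_S)=P[\![\rho_S]\!]\sigma$ for every $S$. By Lemma 7, the highest node $d_S$ has strictly smaller $\delta$ than all the others. This contradicts Lemma 3. ∎

The root is always open. If the main branch had height at least $f(N)$, it would contain a window of that length. Lemmas 14 and 15 therefore give
$$\mathrm{ht}(d_*)<T:=f(N).$$

Put $C'=n!\,C$. The definitions give $f(i+1)\le(C'f(i))^{3\kappa+3}$, and so
$$\log T\le(3\kappa+4)^N\log C'.$$
Here $\kappa$ and $\log C'$ are exponential and $N$ is polynomial. Hence **$T$ is doubly exponential**.

## 7. Proof of Theorem 1

By Section 3, it suffices to treat two reading modes $X_1,X_2$ with closed trees. We give a nondeterministic algorithm for inequivalence.

First compute the exit words, by exhaustive search in exponential space. Then run the procedure of Section 4, guessing the input as needed and keeping $L$ letters of look-ahead. Store only the view at $(d_0,i)$, the heads with their available nodes, and the entries being prepared. Represent each location $b$ by $W(d_0,b)$.

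Reject if a node reaches height $T$. Accept if the two trees in the pair of the current node have different root labels. For a label $(\alpha,X,q,\beta)$, this just compares the outputs of $X$ and of the top mode of $q\beta$.

By (S4), the stored data consist of $O(\kappa T)$ words over $\Lambda$, each of length at most $T$, together with their keys, tags and head components. By Lemma 5, this takes doubly exponential space.

If the trees are equal, no run accepts, by soundness. If they differ, the main run stays below height $T$. By Lemma 7 it reaches a node with $\delta(P(d_i))=\varepsilon$, so it accepts. Savitch's theorem now gives a deterministic algorithm in doubly exponential space. This proves the space bounds in parts 1 and 3.

For the length bound, consider the moments of the main run just before an opening, or just before a letter is read in a race. At each such moment, the current pair of trees is determined by a string of doubly exponential length. Its first difference is the unread input. The pairs at different moments are therefore distinct, so there are at most triply exponentially many such moments. At most $L$ letters are read from one moment to the next.

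Hence $\delta([\![X_1]\!],[\![X_2]\!])$ has at most triply exponential length. For automata, this word is a shortest word in the symmetric difference of the two languages. For schemes, it is the address of a shallowest difference. This proves part 2 and the rest of part 3. ∎
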